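\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PW}{PW}
\DeclareMathOperator{\re}{Re}

\title{Low-rank approximation of analytic kernels at the optimal rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a kernel in which one variable ranges over a compact set $E$ and whose singularities in that variable lie in a set $F$. Webb showed that its rank-$n$ approximation error is $\mathcal{O}(R^{-n})$ for every $R$ below the conformal modulus $\rho$ of $E$ and $F$. We reach the endpoint. If $E$ and $F$ are any two disjoint continua, then the Zolotarev number, and the error for any kernel bounded by $1$, are at most $C\rho^{-n}$, where $C$ is an absolute constant. This is optimal up to the value of $C$. The same rate holds for disconnected sets under a Parreau--Widom condition, and it can fail for general sets. The proof also shows that the Widom factors of every Parreau--Widom set in the plane are bounded, which answers questions of Pommerenke and of Christiansen, Simon and Zinchenko.
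\end{abstract}

\section{Introduction}

Fast algorithms for kernel matrices replace blocks of samples $K(x_i,y_j)$ by matrices of small rank, and their cost is governed by how quickly the error decays with the rank. If $y$ ranges over an interval and $K(x,\cdot)$ is analytic and bounded inside a Bernstein ellipse with parameter $R$, then Chebyshev expansion gives an error $\mathcal{O}(R^{-n})$ at rank $n$ \cite{LR}. Webb \cite{Webb} recently treated general geometry, in which $y$ ranges over a compact set $E$ and $K(x,\cdot)$ is analytic outside a closed set $F$. His main theorem bounds the error in terms of a weighted Zolotarev number. In its explicit form \cite[Thm~1.2]{Webb} it gives $\mathcal{O}(R^{-n})$ for each $R$ strictly below the conformal modulus $\rho=\rho(E,F)=\exp(1/\capa(E,F))$, with an unspecified constant.

The obstacle to taking $R=\rho$ is the size of the Zolotarev number
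\[
Z_n(E,F)=\inf_{\phi\in\mathcal{R}_n}\frac{\max_E|\phi|}{\min_F|\phi|},
\]
where $\mathcal{R}_n$ is the set of rational functions of degree at most $n$. Gonchar \cite{Gonchar} proved that $Z_n\ge\rho^{-n}$ and $Z_n^{1/n}\to\rho^{-1}$; see Widom \cite{Widom72} for the related problem of widths. The ratio $Z_n\rho^n$ equals $1$ for two discs \cite{Starke} and is at most $4$ for two real intervals \cite{BT}. For rough connected sets, the best explicit bound that we know of is Ganelius's $Z_n\le 4000\,n^2\rho^{-n}$, as quoted in \cite[\S1]{RTW}. For Jordan regions whose boundaries have finite total rotation, Rubin, Townsend and Wilber \cite{RTW} improved this to
\[
Z_n\le(2\,\mathrm{Rot}(E)+1)(2\,\mathrm{Rot}(F)+1)\,\rho^{-n}+\mathcal{O}(\rho^{-2n}).
\]
This paper removes both the factor $n^2$ and all dependence on the shape of the sets.

We work in the setting of \cite{Webb}. The sets $E\subset\mathbb{C}$ and $F\subset\Chat$ are compact and disjoint, $F'=\Chat\setminus F$, and $D$ is a compact metric space. An \emph{analytic kernel} is a function $K\in C(D\times F')$ that is analytic in its second variable. A kernel of rank at most $n$ has the form $\sum_{j=1}^nf_j(x)g_j(y)$ with $f_j\in C(D)$ and $g_j\in C(E)$. A \emph{continuum} is a compact connected set with more than one point.

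The pair $(E,F)$ is \emph{regular} if there is a continuous function $U$ on $\Chat$ that is harmonic off $E\cup F$, zero on $E$ and a positive constant on $F$. This is the case when both sets are finite unions of continua. We normalise $U$ to have flux $2\pi$ through its level sets, so that $U=\log\rho$ on $F$. For $1<R\le\rho$ put
\[
M(R)=\sup\{|K(x,\xi)|:x\in D,\ U(\xi)<\log R\}.
\]
This is finite for $R<\rho$, and also for $R=\rho$ if $K$ is bounded.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ with the following property. Let $E$ and $F$ be disjoint continua. Then for all $n\ge1$,
\begin{equation}\label{eq:Z}
\rho^{-n}\le Z_n(E,F)\le C_0\,\rho^{-n}.
\end{equation}
Moreover, for every analytic kernel $K$ and every $1<R\le\rho$ there is a kernel $K_n$ of rank at most $n$ such that
\begin{equation}\label{eq:K}
\sup_{x\in D,\,y\in E}|K(x,y)-K_n(x,y)|\le C_0\,M(R)\,R^{-n}.
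\end{equation}
\end{theorem}

The constant does not depend on the smoothness of the sets or on how close together they are. For every such pair there is a kernel bounded by $1$ whose error is at least $\rho^{-n}$ for all $n$ (Section~\ref{sec:lower}), so only the value of $C_0$ can be improved.

Theorem~\ref{thm:main} also makes Webb's operator bound explicit. Let $\lambda,\mu,\nu$ be Radon measures on $D,E,F$, let $\mathcal{K}$ be the integral operator with kernel $K$, and let $\mathcal{K}'$ be its Grothendieck dual as defined in \cite{Webb}. His Theorem~1.1 bounds the rank-$n$ error by $\|\mathcal{K}'\|$ times the Cauchy--Zolotarev number $Z_n(L^2_\mu(E),L^p_\nu(F))$. His Lemma~3.2 bounds the latter by $Z_{n-s}(E,F)\,Z_s(L^2_\mu(E),L^p_\nu(F))$ for $0\le s\le n$. Hence, for all continua,
\[
\|\mathcal{K}-\mathcal{K}_n\|_{L^2_\mu(E)\to L^2_\lambda(D)}\le C_0\,\rho^{s-n}\,Z_s\bigl(L^2_\mu(E),L^p_\nu(F)\bigr)\,\|\mathcal{K}'\|_{H^p_\nu(F)\to L^2_\lambda(D)}.
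\]
Remark~\ref{rem:L2} gives a version in which neither of the last two factors appears.

The rate $\rho^{-n}$ can fail for arbitrary sets (Section~\ref{sec:fail}), but it needs much less than connectedness. Throughout, critical points are counted with multiplicity.

\begin{theorem}\label{thm:PW}
Let $(E,F)$ be regular, and suppose that the critical points $c$ of $U$ in $\{0<U<\log\rho\}$ satisfy
\begin{equation}\label{eq:PW}
\sum_c\min\{U(c),\,\log\rho-U(c)\}<\infty.
\end{equation}
Then there is a constant $C(E,F)$ such that $Z_n(E,F)\le C(E,F)\rho^{-n}$ for all $n$. Every bounded analytic kernel has an approximation of rank at most $n$ with uniform error at most $C(E,F)\rho^{-n}\sup|K|$.
\end{theorem}

The sum is finite whenever $E$ and $F$ are finite unions of continua, and it allows infinitely many components. We deduce Theorem~\ref{thm:PW} from its polynomial counterpart. For a compact set $X\subset\mathbb{C}$ of positive capacity, let $t_n(X)$ be the least uniform norm on $X$ of a monic polynomial of degree $n$. Let $g$ be the Green function of the unbounded component of $\Chat\setminus X$ with pole at $\infty$, extended by zero. We call $X$ regular if $g$ is continuous. The \emph{Parreau--Widom sum} is $\PW(X)=\sum_cg(c)$, taken over the critical points of $g$ in $\{g>0\}$.

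\begin{theorem}\label{thm:cheb}
There is an absolute constant $C_1$ such that, for every regular compact $X\subset\mathbb{C}$ and all $n\ge1$,
\[
t_n(X)\le C_1\,\mathrm{e}^{3\PW(X)}\capa(X)^n.
\]
In particular, $t_n(X)\le C_1\capa(X)^n$ for every continuum.
\end{theorem}

Pommerenke asked whether the \emph{Widom factors} $t_n(X)/\capa(X)^n$ of a continuum can be unbounded. Andrievskii \cite{And} recounts the history, including a reported counterexample for which he could find no proof. He obtained the bound $\mathcal{O}(\log n)$ for finite unions of continua and $\mathcal{O}(1)$ for quasidiscs; see also \cite{AN}. The case of finitely many components was still listed as open in July 2026 \cite{Lahiry}. For $X\subset\mathbb{R}$, Christiansen, Simon and Zinchenko \cite{CSZ1} proved the bound $2\mathrm{e}^{\PW(X)}$, and they asked whether $\PW(X)<\infty$ implies boundedness in the plane \cite[\S5]{CSZ4}. Theorem~\ref{thm:cheb} shows that it does. The hypothesis is natural, since it is necessary for boundedness on real sets whose pieces have rationally independent harmonic measures \cite{CSYZ}.

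Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. Section~\ref{sec:cheb} proves Theorem~\ref{thm:cheb} by an independent argument, and Section~\ref{sec:PW} deduces Theorem~\ref{thm:PW}. Section~\ref{sec:examples} tests the sharpness of the results, and Section~\ref{sec:conclusion} records what remains open. Except in Section~\ref{sec:PW}, the letter $C$ denotes an absolute constant that may change from line to line.

\section{Proof of the Main Theorem}\label{sec:proof}

We first reduce \eqref{eq:K} to \eqref{eq:Z}. The following lemma is a form of optimal recovery of bounded analytic functions, in the spirit of Fisher and Micchelli \cite{FM}.

\begin{lemma}\label{lem:kernel}
Let $E$ and $F$ be disjoint compact sets, let $K$ be an analytic kernel with $|K|\le M$, and let $\eta>Z_n(E,F)$. There is a kernel $K_n$ of rank at most $n$ with $|K-K_n|\le M\eta$ on $D\times E$.
\end{lemma}

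\begin{proof}
If $\eta\ge1$, take $K_n=0$. Otherwise choose $\phi\in\mathcal{R}_n$, scaled so that $|\phi|<\eta$ on $E$, $|\phi|>1$ on $F$, and no critical value of $\phi$ has modulus $1$. The set $Q=\{|\phi|<1\}$ contains $E$, has smooth boundary, and has closure in $F'$. Let $\omega_y$ be its harmonic measure at $y$. For $f$ analytic near $\overline Q$ and $y\in E$, put
\begin{equation}\label{eq:T}
Tf(y)=f(y)-\phi(y)\int_{\partial Q}\frac{f}{\phi}\dd\omega_y.
\end{equation}
Then $|f-Tf|\le\eta\max_{\partial Q}|f|$ on $E$. If $f$ vanishes at the zeros of $\phi$, with multiplicity, then $f/\phi$ is analytic and $Tf=0$. Hence $Tf=\sum_j\ell_j(f)g_j$, where $g_j\in C(E)$ and the $\ell_j$ are at most $n$ evaluations of $f$ and its derivatives. By Cauchy's formula, $\ell_j(K(x,\cdot))$ is continuous in $x$. Take $K_n(x,\cdot)=T[K(x,\cdot)]$.
\end{proof}

If $E$ and $F$ are continua, then $F_R=\{U\ge\log R\}$ is a continuum containing $F$, and $\rho(E,F_R)=R$. So \eqref{eq:K} follows from Lemma~\ref{lem:kernel} and \eqref{eq:Z} for the pair $(E,F_R)$, after a slight increase of $C_0$.

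\begin{remark}\label{rem:L2}
Minkowski's inequality applied to \eqref{eq:T} shows that the same approximation satisfies
\[
\|\mathcal{K}-\mathcal{K}_n\|_{L^2_\mu(E)\to L^2_\lambda(D)}\le C_0\,\mu(E)^{1/2}R^{-n}\sup_{U(\xi)<\log R}\|K(\cdot,\xi)\|_{L^2_\lambda(D)}.
\]
\end{remark}

It remains to prove the upper bound in \eqref{eq:Z}. Replacing $E$ and $F$ by $\{U\le\epsilon\}$ and $\{U\ge\log\rho-\epsilon\}$ does not decrease $Z_n$, and it multiplies $\rho$ by $\mathrm{e}^{-2\epsilon}$. We may therefore assume that both sets are closed Jordan regions with analytic boundaries. From here on the argument is M\"obius invariant and symmetric in $E$ and $F$. Let $\Phi$ map $\Omega=\Chat\setminus(E\cup F)$ conformally onto $\{1<|w|<\rho\}$, with $\log|\Phi|=U$, and write
\[
u=nU,\qquad L=n\log\rho,\qquad A(s,t)=\{s<u<t\},\qquad G(t)=\{u<t\}.
\]

Let $s\ge0$ and $s+3\le Y\le L$, and let $a$ be bounded and analytic on the collar $A(s,s+3)$. A \emph{splitting of $a$ up to height $Y$} is an identity $a=a_++a_-$ on the collar, with $a_+$ analytic in $G(s+3)$ and $a_-$ analytic in $A(s,Y)$. We write $\|\cdot\|$ for the supremum of each function over its own domain.

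\begin{lemma}\label{lem:split}
There is a splitting up to height $Y$ with $\|a_\pm\|\le C\min(Y,n)\,\|a\|$.
\end{lemma}

This is an application of Wolff's $\bar\partial$ method from the corona theorem, and is proved in Appendix~\ref{app}. The main step is to remove the factor $\min(Y,n)$ from the bound on $a_+$, in exchange for growth of $a_-$. We do this by repeatedly doubling the height. Before each doubling we divide by an approximation to a power of $\Phi$. Raising that power slightly at each stage gains more than Lemma~\ref{lem:split} loses.

\begin{lemma}\label{lem:uniform}
Let $L\ge3$, and let $a$ be bounded and analytic on $A(0,3)$. There is a splitting up to height $L$ with $\|a_+\|\le C\|a\|$ and $\|a_-\|\le C\mathrm{e}^{L/3}\|a\|$.
\end{lemma}

\begin{proof}
Assume that $\|a\|=1$. Let $Y_0$ be a large absolute constant. The constants $C$ that determine how large it must be will not depend on it. If $\min(L,n)\le Y_0$, use Lemma~\ref{lem:split}. Otherwise let $N\ge0$ be the largest integer with $2^NY_0<\min(L,n)$. Put $Y_k=2^kY_0$ for $k\le N$, and $Y_{N+1}=L$. Then
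\begin{equation}\label{eq:levels}
Y_k<n\quad\text{and}\quad\min(Y_{k+1},n)\le2Y_k\qquad(0\le k\le N).
\end{equation}
For $k\le N$, define $m_k=\lfloor n(\tfrac13-Y_k^{-1/2})\rfloor$ and $\theta_k=m_k/n$. Since $1/n<1/Y_k$ and $1-2^{-1/2}>\frac14$, for large $Y_0$ we have $\frac14\le\theta_k\le\frac13$ and
\begin{equation}\label{eq:theta}
\theta_{k+1}-\theta_k\ge\tfrac14Y_k^{-1/2}\qquad(k<N).
\end{equation}

We first construct the multipliers. On $A(0,3)$ we have $|\Phi^{m_k}|=\mathrm{e}^{\theta_ku}\le\mathrm{e}$. Split $\Phi^{m_k}$ there up to height $Y_{k+1}$, and call the plus part $H_k$. It continues analytically to $G(Y_{k+1})$ as $\Phi^{m_k}$ less the minus part. By Lemma~\ref{lem:split} and \eqref{eq:levels},
\[
|H_k|\le CY_k\ \text{ on }G(3),\qquad|H_k-\Phi^{m_k}|\le CY_k\ \text{ on }A(0,Y_{k+1}).
\]
For large $Y_0$ we have $\mathrm{e}^{(Y_k-3)/4}\ge2CY_k$, and so
\begin{equation}\label{eq:mult}
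\tfrac12\mathrm{e}^{\theta_ku}\le|H_k|\le2\mathrm{e}^{\theta_ku}\quad\text{on }A(Y_k-3,Y_{k+1}).
\end{equation}

Next we construct splittings $a=a_+^k+a_-^k$ up to height $Y_k$, for $k=0,\dots,N+1$. The first comes from Lemma~\ref{lem:split}. Given the $k$th, with $k\le N$, put
\[
\varepsilon_k=\mathrm{e}^{-\theta_kY_k}\sup_{A(Y_k-3,Y_k)}|a_-^k|.
\]
By \eqref{eq:mult}, $|a_-^k/H_k|\le2\mathrm{e}\,\varepsilon_k$ on $A(Y_k-3,Y_k)$. Split this quotient up to height $Y_{k+1}$ as $b_++b_-$, with $\|b_\pm\|\le CY_k\varepsilon_k$. Define
\[
a_+^{k+1}=a_+^k+H_kb_+,\qquad
a_-^{k+1}=\begin{cases}a_-^k-H_kb_+&\text{on }A(0,Y_k),\\ H_kb_-&\text{on }A(Y_k-3,Y_{k+1}).\end{cases}
\]
The two formulas agree on the overlap, so this is a splitting of $a$ up to height $Y_{k+1}$. It satisfies
\begin{equation}\label{eq:step}
\|a_+^{k+1}-a_+^k\|\le CY_k^2\varepsilon_k,\qquad
\sup_{A(Y_{k+1}-3,Y_{k+1})}|a_-^{k+1}|\le CY_k\varepsilon_k\,\mathrm{e}^{\theta_kY_{k+1}}.
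\end{equation}
For $k<N$, the second inequality and \eqref{eq:theta} give
\[
\varepsilon_{k+1}\le CY_k\,\mathrm{e}^{-\sqrt{Y_k}/2}\,\varepsilon_k\le\varepsilon_k/8,
\]
provided that $Y_0$ is large. We now fix $Y_0$. Since $\varepsilon_0\le CY_0$, we obtain $Y_k^2\varepsilon_k\le C2^{-k}$ for all $k\le N$.

Take $a_\pm=a_\pm^{N+1}$. Summing the first inequality of \eqref{eq:step} gives $\|a_+\|\le C$, and hence $|a_-|\le C$ on $A(0,3)$. The second inequality with $k=N$ gives $|a_-|\le C\mathrm{e}^{L/3}$ on $A(L-3,L)$. The maximum principle extends this bound to $\Omega$.
\end{proof}

As in the construction of Ganelius \cite[\S3]{RTW}, we now correct $h=\Phi^n$ on each side in turn. The exponent $\frac13$ is less than $\frac12$, so a pass to $F$ and back is a contraction.

\begin{lemma}\label{lem:section}
There is an absolute constant $L_0$ such that, if $L\ge L_0$, there are functions $p_E$ analytic in $\{u<L\}$ and $p_F$ analytic in $\{u>0\}$ with
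\[
p_E=h\,p_F\ \text{ on }\Omega,\qquad|p_E|\le C\ \text{ on }E,\qquad|p_F-1|\le\tfrac12\ \text{ on }F.
\]
\end{lemma}

\begin{proof}
Let $a^0$ be the restriction of $h$ to $A(0,3)$, so that $\|a^0\|\le\mathrm{e}^3$. Given $a^j$, split it as $a_+^j+a_-^j$ by Lemma~\ref{lem:uniform}. On $A(L-3,L)$ we have $|a_-^j/h|\le C\mathrm{e}^{-2L/3}\|a^j\|$. Lemma~\ref{lem:uniform}, with $E$ and $F$ interchanged, gives $a_-^j/h=c_+^j+c_-^j$ on this collar. Here $c_+^j$ is analytic in $\{u>L-3\}$, $c_-^j$ is analytic in $\Omega$, and
\[
\|c_+^j\|\le C\mathrm{e}^{-2L/3}\|a^j\|,\qquad\|c_-^j\|\le C\mathrm{e}^{-L/3}\|a^j\|.
\]
Let $a^{j+1}$ be the restriction of $hc_-^j$ to $A(0,3)$. For large $L_0$ we have $\|a^{j+1}\|\le\frac12\|a^j\|$, so the series $v=\sum_{j\ge0}(a_-^j-hc_-^j)$ converges uniformly on $\Omega$. It satisfies
\[
h-v=\sum_ja_+^j\ \text{ on }A(0,3),\qquad v/h=\sum_jc_+^j\ \text{ on }A(L-3,L).
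\]
Thus $p_E=h-v$ continues analytically across $E$, where $|p_E|\le C$. Similarly $p_F=1-v/h$ continues across $F$, where $|p_F-1|\le C\mathrm{e}^{-2L/3}\le\frac12$.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:main}. If $L<L_0$, then $Z_n\le1\le\mathrm{e}^{L_0}\rho^{-n}$. Otherwise apply Lemma~\ref{lem:section} as stated, and again with $E$ and $F$ interchanged. The second application gives $q_E$ analytic in $\{u<L\}$ and $q_F$ analytic in $\{u>0\}$ with
\[
q_F=(\mathrm{e}^L/h)\,q_E\ \text{ on }\Omega,\qquad|q_F|\le C\ \text{ on }F,\qquad|q_E-1|\le\tfrac12\ \text{ on }E.
\]
The expressions $p_E/q_E$ and $\mathrm{e}^Lp_F/q_F$ agree on $\Omega$. They therefore define a meromorphic function $\phi$ on $\Chat$, which is rational.

Take a level curve of $u$ in $\Omega$ on which $p_E\ne0$. The zeros of $\phi$ are among the zeros of $p_E$ on the side containing $E$ and the zeros of $p_F$ on the other side. By the argument principle, the total number of these is the winding number of $p_E/p_F=h$, which is $n$. So $\phi\in\mathcal{R}_n$. Finally, $|\phi|\le2C$ on $E$ and $|\phi|\ge\mathrm{e}^L/(2C)$ on $F$, which gives $Z_n\le4C^2\rho^{-n}$. \qed

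\section{Chebyshev numbers}\label{sec:cheb}

In this section we prove Theorem~\ref{thm:cheb}. Like Andrievskii \cite{And}, we integrate a kernel that decays faster than the Cauchy kernel over level curves at height about $1/n$. His factor $\log n$ comes from bounding such an integral uniformly over $X$. After passing to the dual problem we need only a geometric mean, and this turns out to be bounded.

Assume that $\PW(X)<\infty$, and put
\[
u=ng,\qquad r=1/|\nabla u|,\qquad d(z)=\dist(z,X),\qquad\delta_Y(z)=\dist(z,\{u\ge Y\}).
\]
Let $\kappa$ be the number of critical points with $u(c)>1$, which is finite. For a noncritical level $s>0$, let $\nu_s$ be the measure $|\nabla u|\,|\mathrm{d}z|/(2\pi)$ on $\{u=s\}$. It has mass $n$. By the coarea formula,
\[
m=\frac1n\int_2^3\nu_s\dd s=\frac{|\nabla u|^2\dd A}{2\pi n}\quad\text{on }S=\{2<u<3\}
\]
is a probability measure, where $\mathrm{d}A$ denotes area.

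We use Ancona's form of Hardy's inequality \cite{Ancona}: if $G\subsetneq\mathbb{C}$ is a simply connected domain and $\varphi$ lies in the Sobolev space $W^{1,2}_0(G)$, then
\begin{equation}\label{eq:hardy}
\int_G\frac{|\varphi|^2}{\dist(\cdot,\partial G)^2}\dd A\le16\int_G|\nabla\varphi|^2\dd A.
\end{equation}

\begin{lemma}\label{lem:geometry}
For $Y\ge6$ and $t\in X$,
\[
\text{\rm(i)}\ \ n\,m\{z:|z-t|<\tfrac12\delta_Y(t)\}\le\frac{Y}{\log2},\qquad
\text{\rm(ii)}\ \int\frac{r^2}{\delta_Y^2}\dd m\le\frac{32}{Y}.
\]
Furthermore, {\rm(iii)} $\int\log^+(r/d)\dd m\le2+\kappa/n$.
\end{lemma}

\begin{proof}
(i) For $2<s<3$, the subharmonic function $\max(u,s)$ has Riesz measure $\nu_s$. It lies between $0$ and $Y$ on the disc of radius $\delta_Y(t)$ about $t$. By Jensen's formula, the concentric disc of half the radius has $\nu_s$-measure at most $Y/\log2$. Now integrate over $s$.

(ii) The components of $\{u<Y\}$ are simply connected, by the maximum principle. Apply \eqref{eq:hardy} on each of them to $\varphi=\min(Y-u,Y/2)$. This function equals $Y/2$ on $S$, and its total Dirichlet integral is $\pi nY$. Hence $\int_S\delta_Y^{-2}\dd A\le64\pi n/Y$, which is (ii).

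(iii) Let $z\in S$ lie on a noncritical level. Let $\psi$ be the local inverse of $u+\mathrm{i}\tilde u$, where $\tilde u$ is a harmonic conjugate, normalised so that $\psi(0)=z$. It solves the autonomous equation $\psi'=1/(2\partial u)(\psi)$, and
\[
u(\psi(\zeta))=u(z)+\re\zeta,\qquad|\psi'(0)|=r(z).
\]
Within $|\zeta|<1$, the function $\psi$ continues along each radius unless it runs into a critical point, which must have $u(c)>1$. Let $\tau(z)\le1$ be the radius of the largest open disc about $0$ in which this does not happen. Let $\ell(z)$ be the length, in the metric $|\nabla u|\,|\mathrm{d}z|$, of the closed level curve through $z$.

We claim that $\psi$ is injective on the disc $|\zeta|<\min(\tau,\ell/2)$. Suppose that $\psi(\zeta_1)=\psi(\zeta_2)$ for two distinct points of this disc. Then $\zeta_2-\zeta_1=\mathrm{i}T$ with $T$ real and $0<|T|<\min(2\tau,\ell)$. By uniqueness for the differential equation, $\psi(\zeta+\mathrm{i}T)=\psi(\zeta)$ on the convex set where both arguments lie in $|\zeta|<\tau$. In particular $\psi(-\mathrm{i}T/2)=\psi(\mathrm{i}T/2)$. So the level curve through $z$ closes up within length $|T|<\ell$, which is a contradiction. Since $\psi$ omits $X$, Koebe's theorem gives $d\ge\frac14r\min(\tau,\ell/2)$, and therefore
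\[
\log^+(r/d)\le\log4+\log(1/\tau)+\log^+(2/\ell).
\]

If $\tau(z)<\beta\le1$, then $z$ is reached from a critical point by a curve along which $u+\mathrm{i}\tilde u$ traces a segment of length less than $\beta$. A critical point of multiplicity $k$ emits $k+1\le2k$ such curves for each direction of the segment. Together they sweep out area at most $2k\pi\beta^2$ in the metric $|\nabla u|\,|\mathrm{d}z|$. Hence $m\{\tau<\beta\}\le\kappa\beta^2/n$, and $\int\log(1/\tau)\dd m\le\kappa/(2n)$.

By the argument principle for $\partial u$, a noncritical level set $\{u=s\}$ consists of $1+\#\{c:u(c)>s\}$ closed curves. For $2<s<3$ this is at most $1+\kappa$. Since $\ell\log^+(2/\ell)\le1$, we obtain $\int\log^+(2/\ell)\dd m\le(1+\kappa)/(2\pi n)$. Adding the three contributions proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cheb}]
Put $W=t_n(X)/\capa(X)^n$. By the Hahn--Banach theorem there is a complex measure $\sigma$ on $X$, of total variation $1$, that annihilates polynomials of degree less than $n$ and has $\int t^n\dd\sigma(t)=t_n(X)$. Then
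\[
f(z)=\int\frac{\mathrm{d}\sigma(t)}{(z-t)^3}=\binom{n+2}{2}\frac{t_n(X)}{z^{n+3}}+\mathcal{O}(z^{-n-4})\qquad(z\to\infty).
\]
We have $r\sim|z|/n$ and $\mathrm{e}^u\sim|z|^n/\capa(X)^n$ at infinity. So the function $v=\log(n|f|r^3)+u$ satisfies
\[
v(\infty)=\log\frac{(n+1)(n+2)W}{2n^2}\ge\log\frac W2.
\]
It is subharmonic in $\{u>0\}\cup\{\infty\}$, except for a logarithmic pole of weight at most $3k$ at each critical point of multiplicity $k$. For noncritical $s\in(2,3)$, the domain $\{u>s\}\cup\{\infty\}$ has Green function $g-s/n$ and harmonic measure $\nu_s/n$ at infinity. Thus
\[
v(\infty)\le\frac1n\int v\dd\nu_s+3\sum_{u(c)>s}\Bigl(g(c)-\frac sn\Bigr).
\]
The last sum is at most $\sum_{u(c)>1}(g(c)-1/n)\le\PW(X)-\kappa/n$. Averaging over $s$ gives
\begin{equation}\label{eq:jensen}
\log W\le C+\int\log(n|f|r^3)\dd m+3\PW(X)-\frac{3\kappa}{n}.
\end{equation}

To estimate $f$, put $Y_j=6\cdot2^j$ for $j\ge0$, and
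\[
\sigma_j(z)=n\,|\sigma|\{t:|z-t|<\tfrac12\delta_{Y_j}(t)\}.
\]
Fubini's theorem and Lemma~\ref{lem:geometry}(i) give $\int\sigma_j\dd m\le CY_j$. For $z\in S$ and $t\in X$, let $j$ be the least index with $|z-t|<\frac12\delta_{Y_j}(t)$. If $j=0$, we use $|z-t|\ge d(z)$. If $j\ge1$, then
\[
\delta_{Y_{j-1}}(z)\le\delta_{Y_{j-1}}(t)+|z-t|\le3|z-t|.
\]
Grouping the points $t$ according to $j$, we find that
\[
n|f|r^3\le\max(1,r/d)^3\,\Sigma,\qquad\text{where}\quad\Sigma=\sigma_0+27\sum_{j\ge1}\Bigl(\frac{r}{\delta_{Y_{j-1}}}\Bigr)^3\sigma_j.
\]
By H\"older's inequality and Lemma~\ref{lem:geometry}(ii),
\[
\int\Bigl(\frac{r}{\delta_{Y_{j-1}}}\Bigr)^{6/5}\sigma_j^{2/5}\dd m
\le\Bigl(\int\frac{r^2}{\delta_{Y_{j-1}}^2}\dd m\Bigr)^{3/5}\Bigl(\int\sigma_j\dd m\Bigr)^{2/5}\le CY_j^{-1/5}.
\]
These bounds are summable, $\int\sigma_0^{2/5}\dd m\le C$, and the power $2/5$ is subadditive. Hence $\int\Sigma^{2/5}\dd m\le C$, and so $\int\log\Sigma\dd m\le C$ by concavity. Together with Lemma~\ref{lem:geometry}(iii), this gives
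\[
\int\log(n|f|r^3)\dd m\le C+\frac{3\kappa}{n}.
\]
Substitution into \eqref{eq:jensen} yields $\log W\le C+3\PW(X)$. A continuum is regular and its Green function has no critical points, which gives the final assertion.
\end{proof}

\section{Disconnected sets}\label{sec:PW}

We now prove Theorem~\ref{thm:PW}. The idea is that, near each plate, $U$ is a multiple of a Green function in a suitable conformal coordinate. In this section constants may depend on $E$ and $F$, but not on $n$. By Lemma~\ref{lem:kernel} it suffices to bound $Z_n$, and we may take $n$ large.

Enlarge the sets so that $E=\{U=0\}$ and $F=\{U=\log\rho\}$, and apply a M\"obius map so that neither contains $\infty$. Then $\Delta U=2\pi(\nu_E-\nu_F)$, where $\nu_E$ and $\nu_F$ are probability measures on $E$ and $F$. Put $V_E(z)=\int\log|z-t|\dd\nu_E(t)$, and define $V_F$ similarly. The function $V_E-V_F$ differs from $U$ by a constant.

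\begin{lemma}\label{lem:poly}
For large $n$ there is a polynomial $p$ of degree at most $n$ such that
\[
\log|p|-nV_E\le C\ \text{ on }E,\qquad\bigl|\log|p|-nV_E\bigr|\le C\ \text{ on }F.
\]
\end{lemma}

\begin{proof}
By the maximum principle, every component $O_j$ of $\Chat\setminus E$ meets $F$, so there are finitely many of them. In each $O_j$ choose a compact connected set containing $F\cap O_j$. Fix a noncritical value $\epsilon\in(0,\frac12\log\rho)$ that is smaller than $U(\infty)$ and smaller than the minimum of $U$ on these sets. Every component of $\{U\ge\epsilon\}$ meets $F$, so each set $F_j=O_j\cap\{U\ge\epsilon\}$ is connected.

The boundary of the bounded open set $G=\{U<\epsilon\}$ consists of finitely many disjoint analytic Jordan curves $\gamma$. Each of them lies in some $F_j$ and bounds a component $G_\gamma$ of $\Chat\setminus F_j$, which is a Jordan domain. Put $E_\gamma=G_\gamma\setminus O_j$. Let $2\pi\alpha_\gamma>0$ be the flux of $U$ through $\gamma$, so that $\sum_\gamma\alpha_\gamma=1$.

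\emph{Reduction to polynomials.} Fix $\gamma$ and write $\alpha=\alpha_\gamma$. The function $w=\exp((U+\mathrm{i}\tilde U)/\alpha)$ maps a neighbourhood of $\gamma$ conformally onto a neighbourhood of the circle $|w|=\mathrm{e}^{\epsilon/\alpha}$. Use it to glue the exterior of this circle to $G_\gamma$. By uniformisation the result is a copy of $\Chat$, in which we place the point $w=\infty$ at infinity. In this sphere the Green function $g$ of $E_\gamma$ equals $U/\alpha$ on $G_\gamma\cap O_j$ and $\log|w|$ on the attached disc. So $E_\gamma$ is regular, and $\PW(E_\gamma)<\infty$ by \eqref{eq:PW}.

Let $k=\lfloor\alpha n\rfloor$. Theorem~\ref{thm:cheb} and the maximum principle give a polynomial $P$ of degree $k$ on this sphere such that $|P|\le C\mathrm{e}^{kg}$ everywhere and $|P|\mathrm{e}^{-kg}\to1$ at infinity. By Jensen's formula, the sum of $g$ over the zeros of $P$ is at most $\log C$. Hence only a bounded number of zeros satisfy $g>\eta:=\epsilon/(2\alpha)$. Move each of them to a fixed point of $E_\gamma$, and call the new polynomial $P_\gamma$. This preserves the leading coefficient and increases the norm on $E_\gamma$ by at most a bounded factor.

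With a new constant $C$, the function $\log C+kg-\log|P_\gamma|$ is nonnegative and harmonic in $\{g>\eta\}\cup\{\infty\}$, and equals $\log C$ at infinity. By Harnack's inequality it is bounded near $\gamma$. Returning to the original sphere, we have a function $P_\gamma$, analytic on $\overline{G_\gamma}$, with $\lfloor\alpha_\gamma n\rfloor$ zeros in $G_\gamma$. It satisfies $|P_\gamma|\le C$ on $E_\gamma$, and $|\log|P_\gamma|-nU|\le C$ in a fixed neighbourhood of $\gamma$.

\emph{Assembly.} On each component of $G$, let $H$ be the sum of the $P_\gamma$ over the boundary curves of that component. Then $|H|\le C$ on $E$. Two different boundary curves $\gamma,\gamma'$ of one component lie in different sets $O_j$, since otherwise that component would lie in two different components of $\Chat\setminus F_j$. Hence a neighbourhood of $\gamma$ lies in $E_{\gamma'}$, and for large $n$ the term $P_\gamma$ dominates $H$ near $\gamma$.

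It follows that $v=\log|H|-nU$ is harmonic, with $|v|\le C$, in a fixed collar $N$ of $\partial G$. By the argument principle, $H$ has $\sum_\gamma\lfloor\alpha_\gamma n\rfloor\le n$ zeros in $G$. Let $p$ be the monic polynomial with these zeros. Then $\Delta v=\Delta(\log|p|-nV_E)$ in $G$.

Fix $\chi\in C_c^\infty(G)$ equal to $1$ near $G\setminus N$. On the whole plane,
\[
\Delta(\chi v)=\Delta(\log|p|-nV_E)+2\nabla\chi\cdot\nabla v+v\,\Delta\chi.
\]
By interior estimates for harmonic functions, the last two terms are uniformly bounded, and they have fixed compact support. Taking logarithmic potentials gives $\chi v=\log|p|-nV_E+\mathcal{O}(1)$ on $E\cup F$. Finally, $\chi v=\log|H|\le C$ on $E$ and $\chi v=0$ on $F$.
\end{proof}

Let $q$ be the polynomial given by Lemma~\ref{lem:poly} with $E$ and $F$ interchanged, and put $\phi=p/q\in\mathcal{R}_n$. The function $\log|\phi|-n(V_E-V_F)$ is at most $C$ on $E$ and at least $-C$ on $F$. The constant value of $V_E-V_F$ on $F$ exceeds its value on $E$ by $\log\rho$. Therefore $Z_n(E,F)\le\mathrm{e}^{2C}\rho^{-n}$. \qed

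\section{Examples}\label{sec:examples}

\subsection{A kernel that attains the rate}\label{sec:lower}

Let $F=\Chat\setminus\mathbb{D}$, where $\mathbb{D}$ is the unit disc, and let $E\subset\mathbb{D}$ be compact. Take $D$ to be the closed unit ball of $H^\infty(\mathbb{D})$ with the topology of locally uniform convergence, and put $K(x,y)=x(y)$. The error of any approximation of rank at most $n$ is at least the Kolmogorov width $d_n$ of $D$ in $C(E)$. Fisher and Micchelli \cite{FM} proved that
\begin{equation}\label{eq:FM}
d_n=\inf\bigl\{\max_E|B|:B\text{ is a Blaschke product of degree at most }n\bigr\}.
\end{equation}
Since $|B|\ge1$ on $F$, we have $d_n\ge Z_n(E,F)\ge\rho^{-n}$. The Riemann map transfers this example to any pair of continua without changing $\rho$. So \eqref{eq:K} is optimal up to the constant.

\subsection{Stars}

The constant $4$ for intervals does not extend to all continua. For $0<a<1$ and an integer $m\ge2$, take
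\[
E=\{y:y^m\in[0,a^m]\},\qquad F=\{z:z^m\in[1,\infty]\}.
\]
Let $\omega=\mathrm{e}^{2\pi\mathrm{i}/m}$. The $m\times m$ Cauchy matrix with entries $(\omega^i-a\omega^j)^{-1}$ is a unitary diagonal matrix times a circulant. Its singular values are $\sigma_{k+1}=ma^k/(1-a^m)$ for $0\le k<m$. The inequality $\sigma_{n+1}\le Z_n(E,F)\,\sigma_1$ for Cauchy matrices \cite{BT} gives $Z_{m-1}\ge a^{m-1}$. On the other hand,
\[
\rho^m=\rho([0,a^m],[1,\infty])\sim16a^{-m}\qquad(a\to0).
\]
Letting $a\to0$ and then $m\to\infty$ shows that $C_0\ge16$ in \eqref{eq:Z}.

\subsection{Higher-order singularities}

Let $E$ and $F$ be continua, and suppose that $M(R)\le A\,(\log(\rho/R))^{-\beta}$ for $1<R<\rho$. For $n\log\rho>1$, the choice $R=\rho\,\mathrm{e}^{-1/n}$ in \eqref{eq:K} gives
\[
\sup_{D\times E}|K-K_n|\le\mathrm{e}\,C_0\,A\,n^\beta\rho^{-n}.
\]
This applies to kernels with multiple poles, for which \cite{Webb} obtains an explicit rate only below the endpoint. Some loss is unavoidable for unbounded kernels. Take $D=E=\overline{\mathbb{D}}$, $F=\{|z|\ge\rho\}$ and $K(x,y)=(1-xy/\rho)^{-2}$. With respect to normalised arc length on the unit circle, the singular values are the numbers $(k+1)\rho^{-k}$, $k\ge0$. So the rank-$n$ error is at least $(n+1)\rho^{-n}$.

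\subsection{Sets for which the endpoint fails}\label{sec:fail}

Let $F=\Chat\setminus\mathbb{D}$, and let $E$ consist of the disc $|y|\le\frac12$ together with the points $y_j=\frac12+\frac1{4j}$, $j\ge1$. A countable set does not affect capacity, so $\rho=2$. We claim that $2^nd_n\to\infty$, and hence that the bounded kernel of Section~\ref{sec:lower} has no approximations with error $\mathcal{O}(\rho^{-n})$.

Otherwise \eqref{eq:FM} gives Blaschke products $B_n$ of degree at most $n$ with $|B_n|\le A2^{-n}$ on $E$, for infinitely many $n$. The functions $f_n(z)=z^{-n}B_n(z)$ are uniformly bounded in $\frac12<|z|<1$. By Jensen's formula, $\log|f_n|$ has nonnegative mean on $|z|=\frac34$. A subsequence therefore converges locally uniformly to a bounded analytic function $f\not\equiv0$. Since $|f_n(y_j)|\le A(2y_j)^{-n}$, the limit vanishes at every $y_j$. This violates the Blaschke condition, because $\sum_j(y_j-\frac12)=\infty$.

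\section{Conclusion}\label{sec:conclusion}

For connected sets, the conformal modulus determines both the Zolotarev numbers and the worst-case low-rank approximation error of bounded analytic kernels, up to an absolute constant. For disconnected sets the rate persists under the Parreau--Widom condition.

Three questions are left open. First, we have not tried to optimise $C_0$. The value implicit in our proof is very large, and we know only that the best value in \eqref{eq:Z} is at least $16$. Second, the constant in Theorem~\ref{thm:PW} depends on the sets in an unspecified way. It would be desirable to bound it through the critical values of $U$ alone, as in Theorem~\ref{thm:cheb}. Third, the real case suggests that $\mathrm{e}^{3\PW(X)}$ can be replaced by $\mathrm{e}^{\PW(X)}$. Our exponent comes from the cube in the kernel $(z-t)^{-3}$.

\appendix

\section{Proof of Lemma~\ref{lem:split}}\label{app}

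Assume that $\|a\|=1$. We construct one splitting bounded by $Cn$ and another bounded by $CY$.

\emph{The bound $Cn$.} Move a point of $F$ to $\infty$. The function $\psi(\zeta)=\Phi^{-1}(\mathrm{e}^{\zeta/n})$ is analytic in $0<\re\zeta<L$, has period $2\pi\mathrm{i}n$, and is injective on discs of radius $\frac12$. Let $\ell\in\{s+\frac12,s+\frac52\}$, and let $t\in\mathbb{C}$ satisfy $|u(t)-\ell|\ge\frac12$. For $\re\zeta=\ell$, Koebe's theorem gives $|\psi(\zeta)-t|\ge|\psi'(\zeta)|/8$. Hence
\[
\frac1{2\pi}\int_{u=\ell}\frac{|\mathrm{d}z|}{|z-t|}\le8n.
\]
Take $a_+$ and $a_-$ to be the Cauchy integrals of $a$ over $\{u=s+\frac52\}$ and $\{u=s+\frac12\}$, with the usual orientations. They are bounded by $8n$ on $\{u\le s+2\}$ and $\{u\ge s+1\}$ respectively. The identities $a_\pm=a-a_\mp$ continue them to the rest of the collar, with the bound $8n+1$.

\emph{The bound $CY$.} We follow Wolff's argument \cite[Ch.~VIII]{Garnett}, in the form that uses Uchiyama's lemma. Identify the Jordan domain $G(Y)$ with $\mathbb{D}$ by a Riemann map. Let $\chi$ be a translate of a fixed smooth function with values in $[0,1]$, equal to $0$ on $(-\infty,s+1]$ and to $1$ on $[s+2,\infty)$. Put
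\[
\Psi=a\,\bar\partial\bigl(\chi(u)\bigr).
\]
This function is smooth and is supported in the compact set $J=\{s+1\le u\le s+2\}$. Cauchy's estimate in the variable $n\log\Phi$ gives $|a'|\le|\nabla u|$ on $J$. Since $u$ is harmonic there, $|\Psi|^2+|\partial\Psi|\le C|\nabla u|^2$ on $J$.

Choose a smooth convex function $\Theta$ with $\Theta=0$ on $(-\infty,s+\frac12]$, $\Theta''\ge1$ on $[s+1,s+2]$ and $\Theta'\le2$. Then $\varphi=\Theta(u)/(2Y)$ is subharmonic and smooth on $\overline{\mathbb{D}}$, it satisfies $0\le\varphi\le1$, and
\begin{equation}\label{eq:carleson}
|\Psi|^2+|\partial\Psi|\le CY\,\Delta\varphi.
\end{equation}

Let $\mathrm{d}\Lambda=\frac1{2\pi}\log\frac1{|z|}\dd A$. By Green's formula, $\int\Delta v\dd\Lambda$ is the mean of $v$ on the unit circle less $v(0)$. Let $k$ be a nonzero polynomial with $k(0)=0$, and write $\|k\|_1$ for the mean of $|k|$ on the circle. The function $k_\epsilon=(|k|^2+\epsilon)^{1/2}$ has subharmonic logarithm, and direct calculation gives
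\[
\Delta(\mathrm{e}^\varphi k_\epsilon)\ge k_\epsilon\,\Delta\varphi,\qquad\Delta k_\epsilon\ge|k'|^2/k_\epsilon.
\]
Applying Green's formula and letting $\epsilon\to0$, we obtain
\begin{equation}\label{eq:green}
\int|k|\,\Delta\varphi\dd\Lambda\le\mathrm{e}\,\|k\|_1,\qquad\int\frac{|k'|^2}{|k|}\dd\Lambda\le\|k\|_1.
\end{equation}

Let $b_0$ be the Cauchy transform of $\Psi$, normalised so that $\bar\partial b_0=\Psi$. Then $\Delta(b_0k)=4(k\,\partial\Psi+k'\Psi)$. Green's formula, the Cauchy--Schwarz inequality, \eqref{eq:carleson} and \eqref{eq:green} give
\[
\Bigl|\frac1{2\pi}\int_0^{2\pi}(b_0k)(\mathrm{e}^{\mathrm{i}\theta})\dd\theta\Bigr|
\le4\int|k||\partial\Psi|\dd\Lambda+4\Bigl(\int\frac{|k'|^2}{|k|}\dd\Lambda\int|k||\Psi|^2\dd\Lambda\Bigr)^{1/2}\le CY\|k\|_1.
\]
Such polynomials are dense in the space of $H^1$ functions that vanish at $0$, whose dual is $L^\infty/H^\infty$. So there is a function $b_1\in H^\infty(\mathbb{D})$ such that $b=b_0-b_1$ satisfies $|b|\le CY$ almost everywhere on the circle.

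Inside the disc, $b$ is the Poisson integral of its boundary values less the Green potential of $\Delta b=4\,\partial\Psi$. The Green potential of $\Delta\varphi$ is the Poisson integral of $\varphi$ less $\varphi$, so it is at most $1$. By \eqref{eq:carleson}, it follows that $|b|\le CY$ throughout $\mathbb{D}$. Now put
\[
a_+=\chi(u)\,a-b\ \text{ on }G(s+3),\qquad a_-=(1-\chi(u))\,a+b\ \text{ on }A(s,Y),
\]
where the products are extended by zero outside the collar. Both functions are analytic because $\bar\partial b=\Psi$. They sum to $a$ on the collar and are bounded by $CY$. \qed

\end{document}
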